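\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\epsilon}
\def\E{\mathcal E}
\def\cH{\mathcal H}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\spt{\operatorname{spt}}

\begin{document}

\title{Open manifolds with partially positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete noncompact manifold of bounded geometry with
$\Ric_k>0$ is an increasing union of handlebodies whose handles have index
less than $k$. No Busemann function is assumed to be proper. For $k=2$ it
follows that the universal cover is diffeomorphic to $\R^n$, also when $n=4$.
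In particular a simply connected, noncollapsed open manifold with $2$-positive
curvature operator is diffeomorphic to $\R^n$, which answers a question of Ni
and Wu for such manifolds. The main tool is a comparison theorem of Toponogov
type. It holds under $\Ric_k\ge0$ once the vertex of the hinge is replaced by a
minimal set.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M^n,g)$ is connected, complete and noncompact, and
$1\le k\le n-1$. One writes $\Ric_k>0$ if
$$
\sum_{i=1}^k \sec(v,e_i)>0
$$
for all orthonormal $v,e_1,\dots,e_k$, and similarly $\Ric_k\ge0$. The cases
$k=1$ and $k=n-1$ are positive sectional and positive Ricci curvature. The
curvature operator is \emph{$2$-positive} if its two smallest eigenvalues have
positive sum. For $n\ge4$ this implies the condition PIC1, namely
$$
R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}>0
$$
for all orthonormal $4$-frames and $\lambda\in[0,1]$. Setting $\lambda=0$ shows
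that PIC1 implies $\Ric_2>0$. We say that $M$ has \emph{bounded geometry} if
its sectional curvature is bounded and its injectivity radius is positive, and
that $M$ is \emph{noncollapsed} if the volumes of its unit balls have a positive
lower bound.

Gromoll and Meyer \cite{GM} proved that $M$ is diffeomorphic to $\R^n$ if
$\sec>0$. Schoen and Yau \cite{SY} proved the same for $n=3$ and $\Ric>0$. Ni
and Wu \cite{NW} showed that a bounded positive curvature operator on an open
manifold of dimension at least three cannot be pinched, and they speculated that
\emph{an open manifold with $2$-positive curvature operator is diffeomorphic to
$\R^n$}. Their pinching theorem has since been extended to PIC1 \cite{DLSST}.
The topological question is also asked for PIC1 (see \cite{T}), and He and Lee
\cite{HL} answered it under Euclidean volume growth.

Here we treat all the conditions $\Ric_k>0$ together. We show that \emph{a
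manifold of bounded geometry with $\Ric_k>0$ is exhausted by handlebodies with
handles of index at most $k-1$} (Theorem \ref{main}). For $k=2$ its universal
cover is therefore diffeomorphic to $\R^n$ (Corollary \ref{ric2}). The same
follows for noncollapsed PIC1 manifolds, with no bound on the curvature and no
further assumption on the volume growth (Corollary \ref{pic}). We do not settle
the question of \cite{NW} completely; what remains is described in the last
section.

We fix $p\in M$ and write $|x|=d(p,x)$ and $d_q=d(q,\cdot)$. A segment is a
minimizing geodesic of unit speed. A plane $P\subset T_xM$ is identified with
the orthogonal projection onto it, and $\tr_P$ is the trace over $P$.

\section{A comparison theorem}

In this section we only assume that $\Ric_k\ge0$. Let $x\ne q$ and $d=d(x,q)$.
Choose a segment from $x$ to $q$, with initial vector $v$ and midpoint $q'$. We
call $u=\frac d2+d_{q'}$ an \emph{upper support} of $d_q$ at $x$. It is smooth
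near $x$ and $u\ge d_q$. At $x$ one has $u=d$, $\nabla u=-v$ and
$\nabla^2u(v,\cdot)=0$. The next lemma is standard (compare \cite{Wu,Shen}).

\begin{lemma}\label{dist}
{\rm(a)} Let $A\ge0$ be a symmetric endomorphism of $T_xM$ whose compression $Q$
to $v^\perp$ satisfies $\tr Q\ge k\|Q\|$. Then
$\tr(A\nabla^2u)\le\frac2d\tr Q$. This applies to every $j$-plane
$A\subset v^\perp$ with $j\ge k$, and to every $(k+1)$-plane $A\subset T_xM$.

{\rm(b)} If $\Ric_k>0$ and $K$ is compact, there is $c>0$ such that
$\tr_P\nabla^2u\le-c$ whenever $x\in K$, $d\ge1/c$ and $P\subset v^\perp$ is a
$k$-plane.
\end{lemma}

\begin{proof}
Let $\gamma$ be the segment, $\ell=d/2$, and let $e_i(t)$ be the parallel
translates of an orthonormal basis of a $k$-plane $P\subset v^\perp$. The index
form gives
$$
\tr_P\nabla^2u\le\frac k\ell-\int_0^\ell\Big(1-\frac t\ell\Big)^2
\sum_i\sec(\gamma',e_i)\,dt .
$$
This proves (b), and (a) for $A=P$. In general $kQ/\tr Q$ has trace $k$ and
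eigenvalues in $[0,1]$, so it is a convex combination of such planes. The
compression of a $(k+1)$-plane has norm at most $1$ and trace at least $k$.
\end{proof}

Following White \cite{Wh} (see also \cite{AS}), we call a nonempty compact set
$\Sigma$ a \emph{$(k,h)$-set}, where $h\ge0$, if it has the following property.
Whenever $\phi$ is smooth near $x\in\Sigma$, $\phi|_\Sigma$ has a local maximum
at $x$ and $\nabla\phi(x)\neq0$, there is a $k$-plane $P\perp\nabla\phi(x)$ with
$\tr_P\nabla^2\phi\le h|\nabla\phi|$. For example, a closed minimal submanifold
of dimension at least $k$ is a $(k,0)$-set.

\begin{lemma}\label{set}
Let $\Sigma$ be a $(k,h)$-set and $r=d(\Sigma,\cdot)$. Suppose that $\phi$ is
smooth near $y\notin\Sigma$, that $\phi\le r$, and that $\phi(y)=r(y)$. Then
$\nu=\nabla\phi(y)$ is a unit vector, $\nabla^2\phi(\nu,\nu)\le0$, and
$\tr_P\nabla^2\phi\le h$ for some $k$-plane $P\perp\nu$.
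\end{lemma}

\begin{proof}
Let $\gamma:[0,\ell]\to M$ be a segment from a nearest point $x\in\Sigma$ to
$y$. Comparing $\phi$ with the upper support of $d_x$ at $y$ gives
$\nu=\gamma'(\ell)$ and $\nabla^2\phi(\nu,\nu)\le0$. For the last assertion we
use the parallel variation of Synge and Frankel. Let $w(t)$ be the parallel
translate of $w\in T_xM$, and let $L(w)$ be the length of the curve
$\exp_{\gamma(t)}w(t)$. The function
$$
\tilde\phi(\exp_xw)=\phi(\exp_yw(\ell))-L(w)
$$
is smooth near $x$, nonpositive on $\Sigma$, and zero at $x$. There
$\nabla\tilde\phi=\gamma'(0)$, and for unit $w\perp\gamma'(0)$ we have
$$
\nabla^2\tilde\phi(w,w)=\nabla^2\phi(w(\ell),w(\ell))
+\int_0^\ell\sec(\gamma',w)\,dt.
$$
Apply the definition to $\tilde\phi$ and translate the resulting plane to $y$.
\end{proof}

We measure the angle between two points $q_0,q_1$, as seen from $\Sigma$, by
making their two excess functions small at the same time. To combine them we use
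$$
\E(a_0,a_1)=\sqrt{a_0^2+3a_0a_1+a_1^2},\qquad a_0,a_1\ge0 .
$$
Away from the origin it satisfies
\begin{equation}\label{E}
\begin{gathered}
(a_0+a_1)^2\le\E^2\le\tfrac54(a_0+a_1)^2,\qquad
1\le\frac{\partial\E}{\partial a_i}\le\frac32,\\
D^2\E=-\frac5{4\E^3}(a_1\,da_0-a_0\,da_1)^2 .
\end{gathered}
\end{equation}
The concavity of $\E$ is what allows $\Sigma$ to have dimension exactly $k$. Put
$C_k=200k(k+1)$.

\begin{theorem}\label{comp}
Let $\Sigma$ be a $(k,h)$-set and $r=d(\Sigma,\cdot)$. Let $0<t_0<t_1$ and
$D>0$, and suppose that $r(q_0),r(q_1)\ge t_1+D$. Set
$$
E_i=r+d_{q_i}-r(q_i),\qquad e(t)=\min_{r=t}\E(E_0,E_1),\qquad
\Lambda=C_k\Big(h+\frac1D\Big).
$$
Then
$$
\frac{e(t_1)}{t_1}\le \exp(\Lambda t_1)\,\frac{e(t_0)}{t_0},
$$
provided that the right hand side is less than $\frac1{10}$.
\end{theorem}

\begin{proof}
Let $a>e(t_0)/t_0$ satisfy $a\exp(\Lambda t_1)\le\frac1{10}$, and put
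$\psi(t)=a(\exp(\Lambda t)-1)/\Lambda$. On $[0,t_1]$ we have
$$
at\le\psi\le at\exp(\Lambda t),\qquad \Lambda\psi<\psi'\le\tfrac1{10},\qquad
\psi''=\Lambda\psi' .
$$
It suffices to rule out $e(t_1)\ge\psi(t_1)$. Assume this inequality. For small
$\e>0$ the function $\E(E_0+\e,E_1+\e)-\psi(r)$ is positive on $\Sigma$ and on
$\{r=t_1\}$, and negative somewhere on $\{r=t_0\}$. Its minimum $-m<0$ over
$\{r\le t_1\}$ is thus attained at a point $y$ with $0<r(y)<t_1$. Note that
$d(y,q_i)\ge D$.

Let $u_i$ be an upper support of $d_{q_i}$ at $y$, with $\nabla u_i(y)=-v_i$.
Consider the equation
\begin{equation}\label{impl}
\E(F_0,F_1)-\psi(\phi)=-m,\qquad F_i=\phi+u_i-r(q_i)+\e .
\end{equation}
The $\phi$-derivative of the left side is at least $1$. So the equation defines
a smooth function $\phi$ near $y$ with $\phi(y)=r(y)$, and $\phi\le r$ by the
choice of $y$. Let $\nu$ and $P$ be given by Lemma \ref{set}. From now on we
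compute at $y$, and write $w_i=\partial\E/\partial a_i\in[1,\frac32]$.

Differentiating (\ref{impl}) once gives $\sum w_i(\nu-v_i)=\psi'\nu$. Let
$\theta_i$ be the angle between $v_i$ and $\nu$, and $\sigma_i=\sin\theta_i$.
Then $\sum w_i(1-\cos\theta_i)=\psi'$, so $\cos\theta_i\ge\frac9{10}$. Moreover
$w_0\sigma_0=w_1\sigma_1>0$, and there is a unit vector $\xi\perp\nu$ with
$$
v_0=\cos\theta_0\,\nu+\sigma_0\xi,\qquad v_1=\cos\theta_1\,\nu-\sigma_1\xi .
$$
Since $1-\cos\theta_i\le\sigma_i^2\le2(1-\cos\theta_i)$, we have
$\sigma_i^2\le2\psi'$ and
$\psi'\le w_0\sigma_0(\sigma_0+\sigma_1)\le4\min_i\sigma_i^2$. Thus
\begin{equation}\label{angle}
\tfrac14\psi'\le\sigma_i^2\le2\psi' .
\end{equation}

Differentiating twice gives, with $\omega=F_1dF_0-F_0dF_1$,
\begin{equation}\label{second}
\psi''d\phi^2+\frac5{4\E^3}\,\omega^2
=(w_0+w_1-\psi')\nabla^2\phi+\sum w_i\nabla^2u_i .
\end{equation}
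On $\nu^\perp$ we have
$\omega=-(F_1\sigma_0+F_0\sigma_1)\langle\xi,\cdot\rangle$. Put $c=|P\xi|$. By
(\ref{E}), (\ref{angle}) and $\E<\psi<\psi'/\Lambda$,
$$
\frac5{4\E^3}\tr_P\omega^2\ge\frac{c^2\psi'}{4\E}\ge\frac{c^2\Lambda}4 .
$$
We contract (\ref{second}) with $A=\nu\otimes\nu+\tau P$, where $\tau>0$. Let
$Q_i$ be the compression of $A$ to $v_i^\perp$. Suppose that
\begin{equation}\label{adm}
k\|Q_i\|\le\tr Q_i\le(k+1)\tau,\qquad i=0,1 .
\end{equation}
Then Lemmas \ref{dist} and \ref{set} give
\begin{equation}\label{key}
\Lambda\psi'+\frac{\tau c^2\Lambda}4\le3\tau h+\frac{6(k+1)\tau}D
\le\frac{6(k+1)}{C_k}\,\tau\Lambda .
\end{equation}

If $c^2\ge\frac1{8k}$, take $\tau=1$. Then $A$ is a $(k+1)$-plane and
(\ref{adm}) holds. Now (\ref{key}) gives $C_k\le192k(k+1)$, which is false.

If $c^2<\frac1{8k}$, take $\tau=6\psi'<1$. Then (\ref{key}) gives
$C_k\le36(k+1)$, which is again false, so it only remains to check (\ref{adm}).
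We have
$$
\tr Q_i=k\tau+\sigma_i^2(1-\tau c^2),
$$
which lies between $k\tau+\frac78\sigma_i^2$ and $(k+1)\tau$. Let $z\perp v_i$
be a unit vector, and let $z'$ be its component orthogonal to both $\nu$ and
$P$. Then
$$
\langle z,\nu\rangle^2=\tan^2\theta_i\,\langle z,\xi\rangle^2
\le\tfrac54\sigma_i^2(c+|z'|)^2\le\tfrac52\sigma_i^2c^2+\tau|z'|^2,
$$
where the last step uses (\ref{angle}). Hence
$\langle Az,z\rangle\le\tau+\frac52\sigma_i^2c^2$, and
$k\|Q_i\|\le k\tau+\frac5{16}\sigma_i^2\le\tr Q_i$.
\end{proof}

We shall use different sets $\Sigma$ at different scales, so we restate the
theorem in terms of the base point. Put
$$
E_q(x)=|x|+d(x,q)-|q|,\qquad
\alpha(t;q_0,q_1)=\frac1t\min_{|x|=t}\E(E_{q_0},E_{q_1}).
$$
For $0<\eta<1$ and $x\ne p$ we have
\begin{equation}\label{last}
E_q(x)\le2\big(\eta+\alpha((1-\eta)|x|;q,x)\big)|x| .
\end{equation}
Indeed, if $y$ attains this minimum then $d(x,y)=\eta|x|+E_x(y)$, and
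$E_q(x)\le E_q(y)+2d(x,y)$.

In the rest of this section and in the next, limits of sequences are taken along
a fixed nonprincipal ultrafilter. Inequalities between sequences are meant for
almost all indices, and the index is usually omitted.

\begin{corollary}\label{limit}
Consider sequences of numbers $0<t\le t'$ and of points $q_0,q_1$ with
$|q_0|,|q_1|>t'$. Suppose that $\bar B(p,s)$ contains a $(k,h)$-set, where
$s/t\to0$ and $ht'\to0$, and that
$$
\kappa=\lim\frac{t'}{\min(|q_0|,|q_1|)-t'}<\infty .
$$
If $\lim\alpha(t;q_0,q_1)\le\theta$ and $\theta\exp(C_k\kappa)<\frac1{10}$, then
$\lim\alpha(t';q_0,q_1)\le\theta\exp(C_k\kappa)$.
\end{corollary}

\begin{proof}
We have $|r-d_p|\le s$ and $|E_i-E_{q_i}|\le2s$. The function $E_i$ is
nondecreasing along shortest segments from $\Sigma$, and $E_{q_i}$ along
segments from $p$. So the minima defining $e$ and $\alpha$ may be taken over
$\{r\ge t\}$ and $\{d_p\ge t\}$. This gives $e(t-s)\le t\alpha(t)+6s$ and
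$t'\alpha(t')\le e(t'+s)+6s$. Apply Theorem \ref{comp} with $t_0=t-s$,
$t_1=t'+s$ and $D=\min(|q_0|,|q_1|)-t'-2s$.
\end{proof}

The simplest case, $h=0$, already has a global consequence. Let $b$ be the
supremum of the Busemann functions $\lim_{T\to\infty}(T-d_{\gamma(T)})$ over all
rays $\gamma$ from $p$.

\begin{corollary}\label{proper}
If $\Ric_k\ge0$ and $M$ contains a closed minimal submanifold of dimension at
least $k$, then $b(x)/|x|\to1$ as $x\to\infty$. In particular $b$ is proper.
\end{corollary}

\begin{proof}
Let $x_i\to\infty$. After passing to a subsequence, segments from $p$ to $x_i$
converge to a ray $\gamma$. Put $q_i=\gamma(2|x_i|)$. If $t_i\to\infty$ slowly
enough, then $\alpha(t_i;q_i,x_i)\to0$. Corollary \ref{limit} gives
$\alpha((1-\eta)|x_i|;q_i,x_i)\to0$ for every $\eta$. By (\ref{last}),
$E_{q_i}(x_i)/|x_i|\to0$. Finally, $|x_i|\ge b(x_i)\ge|x_i|-E_{q_i}(x_i)$.
\end{proof}

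\section{Almost minimal sets}

We now assume that $\Ric_k>0$. Let $h(s)$ be the infimum of all $h$ such that
$\bar B(p,s)$ contains a $(k,h)$-set. This function is nonincreasing. It is also
positive: take $q$ far away, test the set with $-u$ at its point nearest to $q$,
and use Lemma \ref{dist}(b). So there are no compact minimal sets, and we need a
substitute for Corollary \ref{proper}. We find it by counting directions, at
scales where there are as few of them as possible.

\begin{proposition}\label{scale}
Suppose that $s\,h(s)\to0$ as $s\to\infty$, and let $0<\delta<1$. Then there is
a sequence $s_i\to\infty$ with the following property. For any points $x_i$ with
$s_i\le|x_i|\le1/h(s_i)$, there are points $q_i$ such that
$$
\lim h(s_i)|q_i|=\infty,\qquad\lim\frac{E_{q_i}(x_i)}{|x_i|}\le\delta .
$$
\end{proposition}

\begin{proof}
Put $\eta=\delta/4$, and fix $\theta>0$ with
$\theta\exp(C_k/\eta)<\delta/10$. Call a sequence of intervals $[t,t']$
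\emph{short} if $t'h(\sigma)\to0$ for some sequence $\sigma$ with
$\sigma/t\to0$. Subintervals of short intervals are short. By Corollary
\ref{limit} with $\kappa=0$ we have the following.

\smallskip
$(*)$ \emph{If $[t,t']$ is covered by finitely many short intervals,
$|q_0|/t'\to\infty$, $|q_1|/t'\to\infty$ and $\lim\alpha(t;q_0,q_1)\le\theta$,
then $\lim\alpha(t';q_0,q_1)\le\theta$.}
\smallskip

The function
$$
N(t)=\min\Big\{t^{1/4},\ \Big(\sup_{\sigma\ge\sqrt t}\sigma h(\sigma)\Big)^{-1/4}\Big\}
$$
tends to infinity with $t$. For any sequence $t\to\infty$, the interval
$[t/N(t),N(t)t]$ is short. Indeed, for $\sigma=t/N(t)^2$ we have
$N(t)t\,h(\sigma)\le1/N(t)$.

Given a sequence $t\to\infty$, call sequences of points $q_1,\dots,q_m$
\emph{separated at $t$} if $|q_a|/t\to\infty$ for all $a$ and
$\lim\alpha(t;q_a,q_b)>\theta$ for $a\ne b$. Let $y_a$ be the point at distance
$t$ on a segment from $p$ to $q_a$. Then $t\alpha(t;q_a,q_b)\le2d(y_a,y_b)$, so
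volume comparison bounds $m$ in terms of $n$ and $\theta$. Let $m(t)$ be the
largest possible $m$. Among all sequences tending to infinity, choose $t$ with
the least $m(t)$. Set
$$
s=t\sqrt{N(t)},\qquad L=1/h(s).
$$
Then $s/t\to\infty$ and $L/s\to\infty$. The interval $[t,L]$ is covered by
$$
[t,N(t)t],\qquad[N(t)t,L/N(L)],\qquad[L/N(L),L].
$$
All three are short; for the middle one, if it is not empty, take $\sigma=s$.

Choose a family of $m(L)$ sequences separated at $L$. By $(*)$ it is separated
at $t$. Since $m(L)\ge m(t)$, it cannot be enlarged to a bigger family separated
at $t$. Now let $s\le|x|\le L$. As $|x|/t\to\infty$, some member $q$ of the
family satisfies $\lim\alpha(t;q,x)\le\theta$. It also satisfies
$|q|/L\to\infty$, which is the first assertion.

Let $t'=\max\{t,|x|/N(|x|)\}$. Then $\lim\alpha(t';q,x)\le\theta$ by $(*)$. The
interval $[t',(1-\eta)|x|]$ is short, so Corollary \ref{limit} with
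$\kappa\le1/\eta$ gives $\lim\alpha((1-\eta)|x|;q,x)\le\delta/10$. The second
assertion follows from (\ref{last}).
\end{proof}

Assume in addition that $\sec\ge-1$. Then $\nabla^2d_p\le2g$ in the support
sense outside $B(p,1)$. The approximation theorem of Greene and Wu \cite{GW}
provides a smooth function $\rho\ge0$ with
\begin{equation}\label{rho}
|\rho-d_p|\le\tfrac1{100},\qquad|\nabla\rho|\le2,\qquad
\nabla^2\rho\le3g\ \text{ outside a compact set}.
\end{equation}
Fix $j$ with $k\le j\le n$, and let $\lambda>0$. We call a nonempty compact set
$\Sigma$ \emph{$\lambda$-minimal} if, whenever $\phi$ is smooth near
$x\in\Sigma$, $\phi|_\Sigma$ has a local maximum at $x$ and
$\nabla\phi(x)\ne0$, there is a $j$-plane $P\perp\nabla\phi(x)$ with
\begin{equation}\label{lmin}
\tr_P\nabla^2\phi+\lambda\langle\nabla\rho,\nabla\phi\rangle\le0 .
\end{equation}
(For $j=n$ there are no such sets.) A $\lambda$-minimal set is a
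$(k,2\lambda)$-set. In addition, its mean curvature has a definite direction,
away from $p$.

\begin{proposition}\label{escape}
Suppose that $\Ric_k>0$ and $\sec\ge-1$. Then there is no family of
$\lambda$-minimal sets $\Sigma_\lambda$, $0<\lambda\le1$, with uniformly bounded
diameters and with $\lambda\max_{\Sigma_\lambda}d_p\to0$ as $\lambda\to0$.
\end{proposition}

\begin{proof}
Suppose that such a family exists, with diameters at most $D$. Given $\e>0$, we
have $\Sigma_{\e/s}\subset\bar B(p,s)$ for large $s$, so $s\,h(s)\le2\e$. Thus
Proposition \ref{scale} applies. For its sequence $s_i$ put
$\lambda_i=h(s_i)/4$. The $(k,2\lambda_i)$-set $\Sigma_{\lambda_i}$ cannot lie
in $\bar B(p,s_i)$. So it contains a point $x_i$ with $|x_i|>s_i$, and
$h(s_i)|x_i|\to0$. This yields points $q_i$. Let $\delta\to0$, and select one
index for each $\delta$. We obtain sequences $\lambda$,
$\Sigma=\Sigma_\lambda$, $x\in\Sigma$ and $q$ such that, with $R=|x|$ and
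$E=E_q$,
\begin{equation}\label{seq}
R\to\infty,\qquad\lambda R\le1,\qquad\lambda|q|\to\infty,\qquad E(x)/R\to0 .
\end{equation}

We first show that $E$ cannot decrease quickly away from $\Sigma$. Let
$r=d(\Sigma,\cdot)$ and $\mu=\min_\Sigma E$. Choose $\e\to0$ with
$\mu\le\e^2R$ and $\e R\to\infty$. On $\{r\le\e R\}$ both $d_p$ and $d_q$ are at
least $R/2$. Put $B=8(k+1)$ and $\chi(t)=B(2\e t-t^2/R)$. We claim that
\begin{equation}\label{slow}
E+\chi(r)\ge\mu\quad\text{on }\{r\le\e R\}.
\end{equation}
This holds where $r=0$ or $r=\e R$. If it fails, the left side has its minimum
at a point $y$ with $0<r(y)<\e R$, and there $\chi'>0$. Let $u_p,u_q$ be upper
supports of $d_p,d_q$ at $y$. Define $\phi$ near $y$ by requiring that
$\phi(y)=r(y)$ and that $u_p+u_q+\chi(\phi)$ be constant. Then $\phi$ is smooth
and $\phi\le r$. Take $\nu$ and $P$ from Lemma \ref{set}, and trace the Hessian
of this constant over $\Pi=P\oplus\R\nu$. By Lemma \ref{dist}(a),
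$$
0=\tr_\Pi\nabla^2(u_p+u_q)+\chi'\tr_\Pi\nabla^2\phi+\chi''
\le\frac BR+4B\e\lambda-\frac{2B}R<0 .
$$
This proves (\ref{slow}).

Next we show that $E$ is almost constant near $\Sigma$, by the argument of
Abresch and Gromoll \cite{AG}. Choose $x_0\in\Sigma$ with $E(x_0)=\mu$. Put
$T=D+1$ and $f=E-\mu+6B\e T$. On $\bar B(x_0,3T)$ the function $f$ is
$2$-Lipschitz, it is nonnegative by (\ref{slow}), and $\Delta f\le4n/R$ in the
support sense. Also $f(x_0)\to0$. Suppose that $f(y)\ge\beta$ for some
$y\in\bar B(x_0,T)$ and a fixed $\beta\in(0,1)$. Then $f\ge\beta/2$ on
$\bar B(y,\beta/4)$. On the annulus $\beta/4\le d_y\le2T$ consider
$$
G=c\big(d_y^{-n}-(2T)^{-n}\big),\qquad c=\tfrac\beta2\big(\tfrac\beta4\big)^n .
$$
We have $G\le f$ on its boundary, and $\Delta G\ge2nc(2T)^{-n-2}>4n/R$ in the
support sense. So $G\le f$ on the annulus, which contradicts $f(x_0)\to0$.
Therefore
\begin{equation}\label{flat}
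\sup_{\bar B(x_0,T)}|E-\mu|\to0 .
\end{equation}

Finally let $z\in\Sigma$ be nearest to $q$. Let $u$ be an upper support of $d_q$
at $z$, with $\nabla u(z)=-v$, and put $z'=\exp_z(v/10)$. By (\ref{flat}),
$|z'|-|z|\to\frac1{10}$. By (\ref{rho}),
$$
\tfrac1{10}-\tfrac2{100}-o(1)\le\rho(z')-\rho(z)
\le\tfrac1{10}\langle\nabla\rho,v\rangle+\tfrac3{200},
$$
so $\langle\nabla\rho,v\rangle\ge\frac12$. Apply (\ref{lmin}) to $\phi=-u$. With
Lemma \ref{dist}(a) we get
$$
\frac\lambda2\le\tr_P\nabla^2u\le\frac{2j}{|q|-R-D},
$$
which contradicts (\ref{seq}).
\end{proof}

\section{Manifolds with positive intermediate Ricci curvature}

Wu \cite{Wu} and Sha \cite{Sha} used partially convex functions to bound the
indices of critical points. In this way Shen \cite{Shen} proved that \emph{if
$\Ric_k>0$ and the Busemann function is proper, then $M$ has the homotopy type
of a complex of dimension at most $k-1$}. Properness is automatic when
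$\sec\ge0$, but Pan and Wei \cite{PW} showed that it can fail when $\Ric>0$.
Without properness, the homology in codimension one was determined by Shen and
Sormani \cite{SS}. Recently Reiser and Zarei \cite{RZ} proved that the homology
vanishes in degrees greater than $k$ if $\Ric_k\ge0$ and the volume growth is
Euclidean. The results of the previous sections lead to the following theorem.

\begin{theorem}\label{main}
Let $(M^n,g)$ be a complete noncompact manifold of bounded geometry with
$\Ric_k>0$. Then every compact subset of $M$ lies in the interior of a compact
smooth domain which has a handle decomposition with all indices at most $k-1$.
In particular $H_j(M;G)=0$ for all $j\ge k$ and all abelian groups $G$.
\end{theorem}

For $\frac n2+1\le k\le n-1$, the product of $S^{k-1}$ with a paraboloid shows
that the bound $k-1$ cannot be lowered.

The idea is to move a given compact set, by isotopies, towards sets of lower and
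lower dimension. Let $\cD$ be the group of time-one maps of compactly supported
smooth isotopies of $M$. For compact sets write $K\prec Y$ if every neighborhood
of $Y$ contains $\Phi(K)$ for some $\Phi\in\cD$. This relation is transitive,
and $Y\prec F(Y)$ whenever $F$ is a uniform limit of elements of $\cD$. Let
$\cC_j$ be the family of compact sets covered by finitely many smooth images of
$[0,1]^j$. These sets are $j$-rectifiable and have finite Hausdorff measure
$\cH^j$. Every compact set belongs to $\cC_n$.

We need a version of the deformation theorem of Federer and Fleming \cite{FF}
which is realized by isotopies. Write $I_t=[-t,t]^n$.

\begin{lemma}\label{grid}
There are $\e_1,C_1>0$, depending only on $n$, with the following property. Let
$1\le j\le n$ and $0<\delta\le t/10$. Let $Y\subset I_t$ be compact with
$\cH^j(Y)\le\e_1\delta^j$. Then there is a smooth map $F:\R^n\to\R^n$, which is
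a $C^1$ limit of time-one maps of isotopies supported in the interior of $I_t$,
such that
\begin{enumerate}
\item $F$ changes each coordinate by at most $\delta$;
\item $F(Y\cap I_{t-5\delta})$ lies in finitely many affine $(j-1)$-planes;
\item $\int_Y\|\wedge^jdF\|\,d\cH^j\le C_1\cH^j(Y\setminus I_{t-5\delta})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\e_1=2^{-n-2}$ and choose $\tau\in(\R/\delta\Z)^n$ uniformly at random. For
$0<\eta<\delta/4$, call $\tau$ bad if some $y\in Y$ has at least $j$ coordinates
$y_a$ within $\eta$ of $\tau_a+\delta\Z$. Each coordinate projection of $Y$ to
$(\R/\delta\Z)^j$ is compact and has measure at most $\e_1\delta^j$. So we can
fix $\eta$ such that $\tau$ is bad with probability at most $\frac12$.

Let $\beta\ge0$ be smooth, even and $\delta$-periodic, with mean $1$ and with
support within $\eta$ of $\delta\Z$. Put
$$
f_a(s)=\tau_a+\int_{\tau_a}^s\beta(s'-\tau_a)\,ds' .
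$$
This function fixes the points of $\tau_a+\frac\delta2+\delta\Z$. At distance
more than $\eta$ from $\tau_a+\delta\Z$ it is locally constant, with these
points as values. Choose such a fixed point $s_+\in[t-5\delta,t-4\delta]$. For
$s\ge s_+$ replace $f_a$ by $s_++\delta\zeta((s-s_+)/\delta)$. Here $\zeta$ is a
fixed smooth nondecreasing function which vanishes near $0$ and is the identity
on $[1,\infty)$. Do the same near $-t$, and call the result $g_a$. Then
$|g_a(s)-s|\le\delta$, $0\le g_a'(s)\le C+\beta(s-\tau_a)$, and $g_a(s)=s$ for
$|s|\ge t-3\delta$.

Let $0\le\chi\le1$ be smooth and supported in $[-t+\delta,t-\delta]$, with
$\chi=1$ on $[-t+3\delta,t-3\delta]$ and $|\chi'|\le1/\delta$. Define
$$
F_a(x)=x+\Big(\prod_{b\ne a}\chi(x_b)\Big)\big(g_a(x_a)-x_a\big)e_a,\qquad
F=F_n\circ\dots\circ F_1 .
$$
For $0\le\sigma<1$, the map $(1-\sigma)\,\mathrm{id}+\sigma F_a$ changes only
$x_a$, with positive derivative, so it is a diffeomorphism. Hence $F$ is a limit
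of the required kind, and (1) holds.

On $I_{t-5\delta}$ we have $F(x)=(f_1(x_1),\dots,f_n(x_n))$. So if $\tau$ is not
bad, then (2) holds and $\wedge^jdF=0$ on $Y\cap I_{t-5\delta}$. Next,
$dF_a-\mathrm{id}$ has rank at most one, and $x_a$ is unchanged until $F_a$ is
applied. Therefore
$$
\|\wedge^jdF(x)\|\le C\prod_a\big(1+\beta(x_a-\tau_a)\big).
$$
The mean of the right side over $\tau$ is $2^nC$. By Fubini's theorem, (3) holds
for some $\tau$ which is not bad.
\end{proof}

Now let $M$ have bounded geometry. After scaling, $|\sec|\le1$, and normal
coordinates at any point define a chart $\varphi:I_2\to M$ which distorts
lengths by a factor at most $2$. We fix $\rho$ as in (\ref{rho}). For
$Y\in\cC_j$ and $\lambda\ge0$ put
$$
A_Y(\lambda)=\inf_{\Phi\in\cD}\int_{\Phi(Y)}e^{\lambda\rho}\,d\cH^j .
$$
Since $\rho\ge0$ and each $\Phi(Y)$ is compact, $A_Y(\lambda)$ decreases to
$A_Y(0)$ as $\lambda\to0$.

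\begin{lemma}\label{small}
If $Y\in\cC_j$, $j\ge1$ and $A_Y(0)=0$, then $Y\prec Y'$ for some
$Y'\in\cC_{j-1}$.
\end{lemma}

\begin{proof}
Take a maximal $\frac1{10}$-separated set $\{x_a\}$, with charts $\varphi_a$. It
splits into finitely many classes, say $N$, such that within one class the sets
$\varphi_a(I_1)$ are disjoint. Fix $\delta\le1/(20N\sqrt n)$. After an isotopy
we may assume that $\cH^j(Y)$ is as small as we like. Apply Lemma \ref{grid},
with $t=1$, in the finitely many charts of the first class which meet $Y$. By
the area formula the measure grows by at most a factor $C(n)$. So we can treat
the image with the second class, and so on. The composite map $F$ is smooth and
is a uniform limit of elements of $\cD$.

A point of $Y$ starts within $\frac1{10}$ of some $x_a$, and it moves by at most
$\frac1{10}$ in total. When the class of $x_a$ is treated, the point is thus in
$\varphi_a(I_{1-5\delta})$, and (2) applies to it. Hence $Y'=F(Y)$ belongs to
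$\cC_{j-1}$.
\end{proof}

\begin{lemma}\label{large}
If $Y\in\cC_j$, $k\le j\le n$ and $A_Y(0)>0$, then there is a family of
$\lambda$-minimal sets $\Sigma_\lambda$, $0<\lambda\le1$, with uniformly bounded
diameters and with $\lambda\max_{\Sigma_\lambda}d_p\to0$ as $\lambda\to0$.
\end{lemma}

\begin{proof}
Fix $\lambda$ and put $w=e^{\lambda\rho}$. Let $Y_i=\Phi_i(Y)$ be a minimizing
sequence for $A_Y(\lambda)$. A subsequence of the associated varifolds $V_i$
converges to a varifold $V$, with weight measure $\mu$. Since $w$ is proper, no
$\cH^j$ measure escapes to infinity. Thus
\begin{equation}\label{mass}
A_Y(0)\le\mu(M)\le\int w\,d\mu\le A_Y(\lambda).
\end{equation}
For $\Phi\in\cD$ let $J_P\Phi$ be its Jacobian on the plane $P$. The difference
of the weighted measures of $\Phi(Y_i)$ and $Y_i$ is
$\int(w\circ\Phi\cdot J_P\Phi-w)\,dV_i$. The integrand is continuous and has
compact support, so its integral with respect to $V$ is nonnegative. Hence
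\begin{equation}\label{stat}
\int\big(\operatorname{div}_PX+\lambda\langle\nabla\rho,X\rangle\big)\,w\,dV=0
\end{equation}
for all compactly supported vector fields $X$.

Next we prove a lower density bound, by the usual iteration for Plateau's
problem (compare \cite{DDG}). Fix a chart $\varphi$, and put
$m(t)=\mu(\varphi(I_t))$ for $t\le1$. Let
$\delta=(2^{j+1}m(t)/\e_1)^{1/j}$, and suppose that $0<\delta\le t/10$. For
large $i$, Lemma \ref{grid} applies to the part of $Y_i$ in $\varphi(I_t)$. The
weight $w$ varies by at most a factor $C(n)$ on the chart. Comparing $Y_i$ with
its images under diffeomorphisms close to $F$, we obtain from (3) that
$$
\cH^j\big(Y_i\cap\varphi(I_t)\big)\le
C_2\,\cH^j\big(Y_i\cap\varphi(I_t\setminus I_{t-5\delta})\big)+o(1),
$$
with $C_2=C_2(n)>1$. In the limit $m(t-6\delta)\le(1-C_2^{-1})m(t)$. Iterate
this from $t=1$, stopping if $m$ vanishes. The successive values of $\delta$
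decrease geometrically. So there is $c_1=c_1(n)>0$ such that $m(1)\le c_1$
implies $m(\frac12)=0$. Consequently $\mu(\bar B(x,\sqrt n))\ge c_1$ for every
$x\in\spt\mu$.

By (\ref{mass}), $\spt\mu$ is therefore nonempty and is covered by at most
$A_Y(1)/c_1$ open balls of radius $3\sqrt n$. In particular it is compact. Take
the component of the union of these balls which contains a minimum point of
$\rho|_{\spt\mu}$, and let $\Sigma_\lambda$ be the part of $\spt\mu$ in it. This
set is compact and open in $\spt\mu$, and its diameter is bounded independently
of $\lambda$. By (\ref{mass}) again,
$$
\lambda\min_{\Sigma_\lambda}\rho\le\log\big(A_Y(\lambda)/A_Y(0)\big)\to0
\qquad(\lambda\to0).
$$

It remains to check (\ref{lmin}), which is the maximum principle for varifolds
(compare \cite{AS,Wh}). Suppose that it fails for $\phi$ at $x$. Subtracting
$d_x^4$, we make the maximum strict. Then we replace $\phi$ by $e^{T\phi}$ with
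$T$ large. By compactness of the Grassmannian, the left side of (\ref{lmin}) is
now positive for \emph{all} $j$-planes at $x$, hence also at nearby points. Let
$\chi\ge0$ be smooth and nondecreasing, and positive exactly on
$(\phi(x)-\e,\infty)$. For small $\e$ the field $X=\chi(\phi)\nabla\phi$ can be
cut off in a small ball around $x$ without changing it near the part of
$\spt\mu$ in that ball. Since
$\operatorname{div}_PX\ge\chi(\phi)\tr_P\nabla^2\phi$, this contradicts
(\ref{stat}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{large} and Proposition \ref{escape}, $A_Y(0)=0$ for every
$Y\in\cC_j$ with $k\le j\le n$. Let $K$ be compact. Applying Lemma \ref{small}
for $j=n,n-1,\dots,k$, we find $Y\in\cC_{k-1}$ with $K\prec Y$.

Choose a compact smooth domain $W$ containing $Y$ in its interior. Choose a
self-indexing Morse function $f:W\to[0,n+1]$ with $\partial W=f^{-1}(n+1)$, and
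a gradient-like field for it. The domain $H=\{f\le k-\frac12\}$ is built from
handles of index at most $k-1$. The downward flow carries every point of $W$
into the interior of $H$, except for the points converging to critical points of
index at least $k$. These form finitely many submanifolds of dimension at most
$n-k$. By transversality, a small isotopy moves $Y$ off them. The flow, cut off
near $\partial W$, then moves this compact set into the interior of $H$ in
finite time. Since $K\prec Y$, there is $\Phi\in\cD$ with
$\Phi(K)\subset\operatorname{int}H$. The required domain is $\Phi^{-1}(H)$.
\end{proof}

\begin{corollary}\label{ric2}
Let $(M^n,g)$, $n\ge3$, be a complete noncompact manifold of bounded geometry
with $\Ric_2>0$. Then the universal cover of $M$ is diffeomorphic to $\R^n$, and
$\pi_1(M)$ is isomorphic to a subgroup of $\mathbb Q$.
\end{corollary}

\begin{proof}
The case $n=3$ is contained in \cite{SY}, so let $n\ge4$. The universal cover
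satisfies the same hypotheses, so we first assume that $M$ is simply connected.
By the theorem, each compact set lies in a domain $H$ which is a smooth ball $B$
with $1$-handles attached. The complement of the interior of $B$ is simply
connected. So the cores of the handles are homotopic there, with fixed end
points, to disjoint arcs in a collar of $\partial B$. Since $n\ge4$, general
position turns this homotopy into an isotopy. Hence $H$ can be isotoped into a
slightly larger ball, and every compact set lies in an open set diffeomorphic to
$\R^n$. By the lemma of Brown and Stallings (see \cite{Mi1}), which holds in all
dimensions, $M$ is diffeomorphic to $\R^n$.

In general $\pi_1(M)$ is a direct limit of free groups. A finitely generated
subgroup is thus the limit of a sequence of surjections between free groups of
finite rank. The ranks stabilize, and from then on the surjections are
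isomorphisms. So the subgroup is free. It has polynomial growth \cite{Mi2}, so
it is trivial or infinite cyclic. A torsion-free locally cyclic group embeds in
$\mathbb Q$.
\end{proof}

\begin{corollary}\label{pic}
Let $(M^n,g)$, $n\ge4$, be complete, noncompact and noncollapsed. Suppose that
it is PIC1, for instance that its curvature operator is $2$-positive. Then its
universal cover is diffeomorphic to $\R^n$. In particular, no exotic $\R^4$
carries such a metric.
\end{corollary}

\begin{proof}
By the work of Lai \cite{L} and Hochard \cite{Ho}, which extends that of Simon
and Topping, a complete noncollapsed weakly PIC1 metric is the initial value of
a smooth complete Ricci flow $g(t)$, $0\le t\le T$. This flow is weakly PIC1 and
noncollapsed, and its curvature is bounded by $C/t$. Hence $g(T)$ has bounded
geometry \cite{CGT}. The PIC1 cone is convex and invariant under Hamilton's ODE
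\cite{BS}, and the initial curvature lies in its interior. By the strong maximum
principle \cite{Ha}, applied on compact domains, $g(T)$ is strictly PIC1. So it
has $\Ric_2>0$, and Corollary \ref{ric2} applies.
\end{proof}

\section{Discussions}

Two things separate Corollary \ref{pic} from a full answer to the question of Ni
and Wu. The first is collapsing. Theorem \ref{comp} and Proposition \ref{scale}
need no bound on the geometry, but Lemmas \ref{small} and \ref{large} do. In a
collapsed manifold, the volume of an essential cycle might decay like a power of
its distance from $p$. Its mean curvature would then be of order $1/s$ rather
than $o(1/s)$, and our argument does not exclude this.

The second is the fundamental group. We have not shown that the subgroup of
$\mathbb Q$ in Corollary \ref{ric2} is trivial when $n\ge4$. This concerns
cycles of dimension $k-1$, to which the comparison theorem does not apply. We
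expect that every complete noncompact manifold with $\Ric_2>0$ is diffeomorphic
to $\R^n$.

\end{document}
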